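\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Surface waves and the existence of solutions\\ to the dynamic Signorini problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the existence of solutions to the dynamic Signorini problem, which describes the frictionless contact of a linearly elastic body with a rigid obstacle. The dimension is two or higher, the initial data are only required to have finite energy, and there is no viscosity. The result holds for every isotropic medium that is smooth near the contact surface, and for anisotropic media under a condition on the surface impedance tensor. The solutions are continuous in the energy norm, satisfy the contact conditions at every positive time, and obey the energy inequality up to an arbitrarily small error. The analysis rests on the semiclassical description of elastic surface waves by de Hoop, Iantchenko, Nakamura and Zhai \cite{dHINZ}. We first construct motions in which the pressure may act across an open gap. We then close the gap under the pressure with forced surface waves that are slightly faster than the Rayleigh wave, and iterate.
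\end{abstract}

\section{Introduction}

We study the motion of a linearly elastic body, part of whose boundary can touch a rigid obstacle. The gap between the body and the obstacle is nonnegative, the obstacle exerts a nonnegative normal pressure, and the pressure acts only where the gap is closed. We show that the initial value problem has a solution on any time interval, for all admissible data of finite energy.

The static problem, posed by Signorini, was solved by Fichera \cite{Fichera}. The dynamic problem has been open since the work of Duvaut and Lions \cite{DL}; for its status see Eck, Jaru\v{s}ek and Krbec \cite{EJK}, Doyen, Ern and Piperno \cite{DEP}, and Chouly, Hild and Renard \cite{CHR}. The closest results concern the scalar wave equation. Lebeau and Schatzman \cite{LS} proved existence, uniqueness and conservation of energy in a half space, and Kim \cite{Kim} obtained weak solutions in smooth bounded domains. For the elastic system, existence is known after a change of the model. Jaru\v{s}ek \cite{Jarusek} and Petrov and Schatzman \cite{PS} treated viscoelastic bodies, and Martins and Oden \cite{MO} allowed the body to penetrate the obstacle. To our knowledge, there has been no existence theorem for general data for the purely elastic system in dimension two or higher.

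Surface waves account for the difference between the scalar equation and the system. The scalar boundary symbol, $(|\xi|^2-\omega^2)^{1/2}$, has a nonnegative real part. In an elastic body, the response of the gap to the pressure has a pole at the Rayleigh velocity and is negative just above it. A pressure that travels at such a velocity draws the surface towards the obstacle. We use this effect to construct solutions.

Our tool is the analysis of de Hoop, Iantchenko, Nakamura and Zhai \cite{dHINZ}, who do not consider contact. They reduce a high-frequency wave near the boundary to an ordinary differential system in the stretched depth. They locate the Rayleigh mode at the velocity where an eigenvalue of the surface impedance tensor, which decreases with the velocity, passes through zero. This criterion is due to Barnett and Lothe \cite{BL}. We apply the same reduction beyond the crossing. By adding many harmonics, we gather a given pressure on thin moving strips and, at the same time, narrow the gap on those strips. The energy that this requires is comparable to the integral of the product of the pressure and the gap.

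Several other ideas enter. The reversed response to a moving load is classical in mechanics; see Cole and Huth \cite{CH} and Craggs and Roberts \cite{CR}. Comninou and Dundurs \cite{CD} found interface waves with separation zones in the same range of velocities. The exponentially small width of our strips is the critical scaling of Cioranescu and Murat \cite{CM}. The successive removal of a defect by oscillations is the method of Nash \cite{Nash}. It was brought to fluid mechanics by De Lellis and Sz\'ekelyhidi \cite{DLS}, and Wiedemann \cite{Wiedemann} used it to obtain weak solutions of the Euler equations for all data.

We emphasize that our result is an existence theorem. It does not select a physically preferred motion, and it does not give exact conservation of energy. It does allow us to bound the work done by the obstacle on the body by any given positive number.

The paper proceeds as follows. In Section~\ref{sec:2}, we formulate the problem and introduce relaxed pairs, for which the pressure may act across an open gap. In Section~\ref{sec:3}, we discuss the surface impedance tensor and construct forced surface waves. In Section~\ref{sec:4}, we show that relaxed pairs exist and satisfy uniform estimates. In Section~\ref{sec:5}, we reduce their defect. The existence theorem, Theorem~\ref{main}, is stated and proved in Section~\ref{sec:6}.

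\section{The contact problem}\label{sec:2}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain with outer unit normal $\nu$. The displacement $u$ satisfies
\[
 \rho\,\partial_t^2u-\operatorname{div}\sigma(u)=F\quad\text{in }(0,T)\times\Omega,\qquad
 \sigma(u)=\mathbf C\varepsilon(u),
\]
where $\varepsilon(u)$ is the symmetric gradient. The density $\rho$ and the stiffness tensor $\mathbf C=(c_{ijkl})$ are bounded and measurable. We require $c_{ijkl}=c_{jikl}=c_{klij}$ and, for some $c_0>0$, that $\rho\ge c_0$ and $\mathbf C\varepsilon:\varepsilon\ge c_0|\varepsilon|^2$ for all symmetric matrices $\varepsilon$.

Contact can occur on a relatively open set $\Gamma\subset\partial\Omega$, which may be the whole boundary. In a neighborhood of $\overline\Gamma$, the boundary is $C^\infty$ and the coefficients are $C^\infty$ up to the boundary. The body is clamped on a closed, possibly empty, set $\Gamma_D\subset\partial\Omega\setminus\Gamma$, and the traction is prescribed on $\partial\Omega\setminus(\Gamma\cup\Gamma_D)$. On $\Gamma$ we impose
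\begin{equation}\label{signorini}
 \sigma(u)\nu=-p\,\nu,\qquad p\ge0,\qquad g-u\cdot\nu\ge0,\qquad p\,(g-u\cdot\nu)=0,
\end{equation}
where $g$ is the gap in the reference configuration. We make

\begin{assumption}\label{assu}
For each $x\in\overline\Gamma$ there are a tangent vector $\xi\ne0$ and a subsonic frequency $\omega$ such that $\cZ=\cZ(x,\xi,\omega)$ is invertible and $\nu\cdot\cZ^{-1}\nu<0$.
\end{assumption}

\noindent
Here $\cZ$ is the surface impedance tensor. We define it in Section~\ref{sec:3}, where we also show that every isotropic medium satisfies the assumption.

\subsection{Variational formulation}

Let $H=L^2(\Omega,\rho\,dx;\R^n)$, with inner product $(\cdot,\cdot)$. Let $V$ be the closure in $H^1(\Omega;\R^n)$ of the smooth fields that vanish near $\Gamma_D$. The embeddings $V\subset H\subset V'$ are compact. We set
\[
 \pair{Av}{\psi}=a(v,\psi)=\int_\Omega\mathbf C\varepsilon(v):\varepsilon(\psi)\,dx,\qquad
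 \gamma v=-v\cdot\nu|_\Gamma .
\]
By Korn's inequality, $\|v\|_V^2=a(v,v)+\|v\|_H^2$ defines a norm equivalent to the $H^1$ norm. We assume that $g=\gamma u_g$ for some $u_g\in V$, and write $K_g=\{v\in V: g+\gamma v\ge0\}$. Displacements and loads belong to
\[
 \cE=C([0,T];V)\cap C^1([0,T];H),\qquad \cF=L^1(0,T;H)+W^{1,1}(0,T;V').
\]
We use $\|u\|_\cE=\sup_t(\|u(t)\|_V+\|\dot u(t)\|_H)$ and the usual norm of a sum on $\cF$. Prescribed tractions are included in the load.

\begin{definition}\label{def}
Let $u_0\in K_g$, $u_1\in H$ and $F\in\cF$. A solution of the dynamic Signorini problem is a function $u\in\cE$ with $u(0)=u_0$ and $\dot u(0)=u_1$ such that
\[
 p:=\ddot u+Au-F\in L^1(0,T;V')\cap C((0,T];V')
\]
and, for every $t\in(0,T]$,
\begin{equation}\label{VI}
 u(t)\in K_g,\qquad \pair{p(t)}{v-u(t)}\ge0\quad\text{for all }v\in K_g .
\end{equation}
\end{definition}

Condition (\ref{VI}) is the usual variational form of (\ref{signorini}). Integration in time gives the weaker formulation used in \cite{Kim}.

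The energy is $E_u=\frac12(\|\dot u\|_H^2+a(u,u))$, and the work done by the obstacle is
\[
 W(u,F)(t)=E_u(t)-E_u(0)-\int_0^t\pair{F}{\dot u}\,ds .
\]
For the $W^{1,1}$ part of $F$, the integral is defined by integration by parts. Thus
\begin{equation}\label{work}
 \Big|\int_0^t\pair{F}{\dot u}\,ds\Big|\le C\|F\|_\cF\,\sup_s\big(\|u(s)\|_V+\|\dot u(s)\|_H\big).
\end{equation}

Replacing $(u,F)$ by $(u+u_g,F+Au_g)$ changes neither $p$ nor $W$. We therefore take $g=0$ from now on, and write $K=K_0$. The initial data $u_0\in K$ and $u_1\in H$ are fixed, and constants may depend on them.

\subsection{Pressures}

Let $K^*=\{p\in V':\pair pv\ge0\text{ for all }v\in K\}$, and write $p\preceq q$ if $q-p\in K^*$. Then (\ref{VI}) says that
\begin{equation}\label{compl}
 u(t)\in K,\qquad p(t)\in K^*,\qquad \pair{p(t)}{u(t)}=0 .
\end{equation}
Elements of $K^*$ vanish on $\ker\gamma$. We identify a function $p\in C_c^\infty(\Gamma)$ with the functional $v\mapsto\int_\Gamma p\,\gamma v$. We denote by $K_c$ the set of $v\in K$ for which $\gamma v$ is continuous. For $0<t\le T$ we set
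\[
 \|\psi\|_t=\|\psi\|_V+t^{-1}\|\psi\|_H .
\]

\begin{lemma}\label{cone}
{\rm(i)} The nonnegative functions in $C_c^\infty(\Gamma)$ are dense in $K^*$, and $K_c$ is dense in $K$.

{\rm(ii)} For each $\psi\in V$ there is $\psi^\sharp$ with $\psi^\sharp\pm\psi\in K$, $\|\psi^\sharp\|_V\le C\|\psi\|_V$ and $\|\psi^\sharp\|_H\le C\|\psi\|_H$. If $-q\preceq p\preceq q$, then $|\pair p\psi|\le\pair q{\psi^\sharp}$.

{\rm(iii)} For any finite family $p_j\in K^*$, we have $\sum\|p_j\|_{V'}^2\le C\|\sum p_j\|_{V'}^2$.

{\rm(iv)} If $p\in V'$ vanishes on $\ker\gamma$ and $|\pair p\psi|\le\|\psi\|_t$ for all $\psi$, then $\|p\|_{V'}\le Ct^{-1/2}$.
\end{lemma}

\begin{proof}
The first statement in (i) is the bipolar theorem. Let $\tilde\nu$ be a smooth vector field on $\R^n$ that equals $\nu$ on $\Gamma$. If smooth fields $\psi_j\in V$ converge to $\psi\in K$, then so do
\[
 \psi_j-(\psi_j\cdot\tilde\nu)_+\tilde\nu+(\psi\cdot\tilde\nu)_+\tilde\nu .
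\]
Their images under $\gamma$ are $(\gamma\psi_j)_+$, which proves (i).

In (ii) we take $\psi^\sharp=-|\psi\cdot\tilde\nu|\,\tilde\nu$ and write $2\psi=(\psi^\sharp+\psi)-(\psi^\sharp-\psi)$. By (ii), $\|\sum\pm p_j\|_{V'}\le C\|\sum p_j\|_{V'}$ for any signs. Averaging the square over the signs gives (iii).

For (iv), we multiply $\psi$ by $(1-\operatorname{dist}(x,\partial\Omega)/t)_+$, which does not change $\gamma\psi$. The $L^2$ norm of $\psi$ on a boundary layer of width $t$ is at most $Ct^{1/2}\|\psi\|_V$. Hence the product has $\|\cdot\|_t$ norm at most $Ct^{-1/2}\|\psi\|_V$.
\end{proof}

\subsection{Relaxed pairs}

We first give up the last condition in (\ref{compl}).

\begin{definition}
A relaxed pair $S=(u,p)$ consists of $u\in\cE$ and $p\in C^\infty([0,T]\times\Gamma)$ such that
\begin{enumerate}
\item $u(0)=u_0$ and $\dot u(0)=u_1$;
\item $\gamma u$ is continuous and nonnegative on $(0,T]\times\Gamma$;
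\item $p$ is nonnegative and has compact support in $(0,T]\times\Gamma$;
\item the load $\cL S:=\ddot u+Au-p$ belongs to $\cF$.
\end{enumerate}
Its defect is $d(S)=\sup_t\pair{p(t)}{u(t)}$.
\end{definition}

The relaxed pairs form a convex set, $\cS$. We use the norm $\|S\|=\|u\|_\cE+\|p\|_\cP$, where
\[
 \|p\|_\cP=\sup_{0<t\le T}\Big(\sup_{\psi\ne0}\frac{|\pair{p(t)}\psi|}{\|\psi\|_t}+|\pair{p(t)}{u_0}|\Big).
\]
If $u\in\cE$ and $u(0)=u_0$, then $\|u(t)-u_0\|_t\le3\|u\|_\cE$. Consequently, for any $p$,
\begin{equation}\label{bilinear}
 |\pair{p(t)}{u(t)}|\le\|p\|_\cP\,(1+3\|u\|_\cE).
\end{equation}
For $S\in\cS$, the linear energy identity (Appendix~\ref{app}) gives
\begin{equation}\label{WS}
 W_S(t):=W(u,\cL S)(t)=\pair{p(t)}{u(t)}-\int_0^t\pair{\dot p}{u}\,ds .
\end{equation}
In particular, $d(S)$ and $W_S$ depend only on $p$ and $\gamma u$.

\section{Forced surface waves}\label{sec:3}

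\subsection{The surface impedance tensor}

We fix $x\in\overline\Gamma$ and a tangent vector $\xi\ne0$, and freeze the coefficients at $x$. With summation over repeated indices, let
\[
 \mathsf T_{il}=c_{ijkl}\nu_j\nu_k,\qquad \mathsf R_{il}=c_{ijkl}\xi_j\nu_k,\qquad \mathsf Q_{il}=c_{ijkl}\xi_j\xi_k .
\]
Let $Z\le0$ be the coordinate along $\nu$. For a wave with tangential wave vector $\xi$, frequency $\omega$ and depth profile $U(Z)$, the equation and the traction become
\[
 L_0U=-\mathsf TU''-\ii(\mathsf R+\mathsf R^T)U'+(\mathsf Q-\rho\omega^2)U,\qquad
 N_0U=\mathsf TU'(0)+\ii\mathsf R^TU(0).
\]
We call $\omega$ \emph{subsonic} if $\mathsf T\zeta^2+(\mathsf R+\mathsf R^T)\zeta+\mathsf Q-\rho\omega^2$ is positive definite for all $\zeta\in\R$. This means that $|\omega|/|\xi|$ is below the limiting velocity, and it is an open condition.

For subsonic $\omega$, the form of $L_0$ is coercive on $H_0^1(\R^-)$ by Plancherel's theorem. Each $e\in\mathbb C^n$ is therefore the boundary value of a unique exponentially decaying solution $U_e$ of $L_0U=0$. The surface impedance tensor is defined by $\cZ e=N_0U_e$, and it is smooth in all parameters. Green's formula shows that $\cZ$ is Hermitian and that
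\begin{equation}\label{mono}
 \frac{\partial\cZ}{\partial(\omega^2)}\,e\cdot\bar e=-\rho\int_{-\infty}^0|U_e|^2\,dZ<0,\qquad e\ne0;
\end{equation}
compare \cite[Section~4]{dHINZ}. A subsonic Rayleigh wave is a solution $U_e\neq0$ with $\cZ e=0$.

\begin{proposition}\label{rayleigh}
Suppose that at each $x\in\overline\Gamma$ there is, in some direction, a subsonic Rayleigh wave with $e\cdot\nu\ne0$. Then Assumption~\ref{assu} holds. In particular, it holds for all isotropic media.
\end{proposition}

\begin{proof}
Let $\omega_R$ be the frequency of the wave, and let $\Pi$ be the orthogonal projection onto $\ker\cZ(\omega_R)$. By (\ref{mono}), $\Pi\cZ'\Pi$ is negative definite on this kernel, where the prime denotes the derivative in $\omega^2$ at $\omega_R$. By the Schur complement formula, $\cZ(\omega)$ is invertible for $\omega\neq\omega_R$ near $\omega_R$, and
\[
 (\omega^2-\omega_R^2)\,\cZ(\omega)^{-1}\to\Pi(\Pi\cZ'\Pi)^{-1}\Pi\qquad\text{as }\omega\to\omega_R .
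\]
Since $\Pi\nu\ne0$, we have $\nu\cdot\cZ^{-1}\nu<0$ when $\omega^2$ is slightly larger than $\omega_R^2$.

In an isotropic medium there is a subsonic Rayleigh wave \cite{Rayleigh}. It is the sum of a decaying P wave and a decaying S wave, polarized in the plane of $\xi$ and $\nu$. If its normal displacement vanished on the surface, then the vanishing of the shear traction would force its curl to vanish there. The S part would then be zero. The P part would be zero as well, because a decaying P wave has nonzero normal displacement.
\end{proof}

Assumption~\ref{assu} is stable under small uniform changes of the coefficients. It thus also holds for all media sufficiently close to a given isotropic one.

\subsection{Construction of the waves}

We cover $\overline\Gamma$ by finitely many boundary charts $O$, with coordinates $x'=(x_1,\dots,x_{n-1})$ defined near $\overline O$. By Assumption~\ref{assu}, we can choose the charts, and a constant $\omega$ for each of them, with the following property. At all points of $\overline O$, and with $\xi$ the tangential gradient of $x_1$, the frequency $\omega$ is subsonic, $\cZ$ is invertible, and
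\[
 \kappa(x'):=-\nu\cdot\cZ^{-1}\nu>0 .
\]
These charts remain fixed. In each of them we use the phase $\phi=x_1-\omega t$ and the signed distance $z\le0$ to the boundary. We let $\Theta(x',Z)$ be the decaying solution of $L_0\Theta=0$ with $N_0\Theta=-\nu$. Then
\begin{equation}\label{sign}
 -\nu\cdot\Theta(x',0)=-\kappa(x').
\end{equation}
Let $\chi_0(z)$ be a fixed cutoff with small support that equals one near zero.

\begin{lemma}\label{wkb}
Let $f$ be smooth, with compact support in $(0,T]\times(O\cap\Gamma)$. There are profiles $U_0=f\Theta$, $U_1$ and $U_2$ such that, for $\lambda\ge1$,
\[
 \mathcal U_\lambda f=\chi_0(z)\,e^{\ii\lambda\phi}\sum_{j=0}^2\lambda^{-1-j}U_j(t,x',\lambda z)
\]
satisfies
\[
 \big\|(\partial_t^2+A)\,\mathcal U_\lambda f-fe^{\ii\lambda\phi}\big\|_\cF\le C\lambda^{-2}\|f\|_{C^4}.
\]
Here $fe^{\ii\lambda\phi}$ is viewed as a pressure. Each $U_j$ is obtained from $f$ by a fixed differential operator of order $j$ in $(t,x')$. The coefficients of this operator and all their derivatives decay exponentially in $Z$.
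\end{lemma}

\begin{proof}
We conjugate $\rho\partial_t^2-\operatorname{div}\sigma$ with $e^{\ii\lambda\phi}$, substitute $z=Z/\lambda$, and expand the coefficients by Taylor's formula. The result is
\[
 \lambda^2L_0+\lambda L_1+L_2+\lambda^{-1}L_3(\lambda).
\]
The operator $L_j$ has order at most $\min(j,2)$ in $(t,x')$. Its coefficients grow at most polynomially in $Z$, uniformly in $\lambda$. The traction on $z=0$ becomes $\lambda N_0+N_1$, with $N_1$ of first order in $x'$.

The problem $L_0U=G$, $N_0U=e$ has a unique exponentially decaying solution whenever $G$ decays exponentially, and this solution depends smoothly on parameters. Indeed, we solve the Dirichlet problem and then correct the traction, using that $\cZ$ is invertible. We can therefore define $U_1$ and $U_2$ by
\begin{align*}
 L_0U_1&=-L_1U_0, & N_0U_1&=-N_1U_0,\\
 L_0U_2&=-L_1U_1-L_2U_0, & N_0U_2&=-N_1U_1 .
\end{align*}
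The remaining body force is $O(\lambda^{-2})$ uniformly, as the terms with derivatives of $\chi_0$ are exponentially small. The traction is $e^{\ii\lambda\phi}(-f\nu+\lambda^{-3}N_1U_2)$. Its second term is $O(\lambda^{-2})$ in $W^{1,1}(0,T;V')$.
\end{proof}

\section{Construction of relaxed pairs}\label{sec:4}

In this section, we construct relaxed pairs whose load is close to a given one. We do not use Assumption~\ref{assu}. We limit the rate at which the pressure can grow, so that it has to build up before the gap closes. The permitted growth is placed at the times when the defect is largest. It is essential that the bounds below do not depend on $\delta$.

\begin{proposition}\label{relaxed}
Given $R\ge1$ and $0<\epsilon\le1$, there are constants $B_0=B_0(R)$ and $B=B(R,\epsilon)$ with the following property. For every $F$ with $\|F\|_\cF\le R$ and every $0<\delta\le1$, there is $S=(u,p)\in\cS$ such that
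\[
 \|\cL S-F\|_\cF<\delta,\qquad \|u\|_\cE\le B_0,\qquad \|S\|\le B,\qquad d(S)\le\epsilon,\qquad \sup_tW_S(t)\le\epsilon .
\]
\end{proposition}

\begin{proof}
The proof involves a parameter $M\ge1$, which will be chosen in terms of $R$ and $\epsilon$. Constants called $C$ are independent of $R$, $M$, $F$ and $\delta$. Constants called $B$ may depend on $R$ and $M$, but not on $F$ or $\delta$.

\medskip\noindent
\textbf{Removal of the initial velocity.}
We write $u_1=\sum\psi_j$, with $\psi_j\in C_c^\infty(\Omega)$ and $\sum\|\psi_j\|_H<\infty$. We choose $0<\sigma_j\le1$ with $\sum\sigma_j\|\psi_j\|_V<\infty$, and $\beta\in C_c^\infty(\R)$ with $\beta(0)=0$ and $\beta'(0)=1$. Then
\[
 u_*(t)=\sum_j\sigma_j\,\beta(t/\sigma_j)\,\psi_j
\]
belongs to $\cE$ and satisfies $u_*(0)=0$, $\dot u_*(0)=u_1$ and $\gamma u_*=0$. Moreover, $\ddot u_*\in L^1(0,T;H)$ and $Au_*\in W^{1,1}(0,T;V')$. Since $H$ is dense in $V'$, the space $C_c^\infty((0,T);H)$ is dense in $\cF$. We pick $G$ in this space with
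\begin{equation}\label{G}
 \|G-(F-\ddot u_*-Au_*-Au_0)\|_\cF<\delta/2 .
\end{equation}
Then $\|G\|_\cF\le CR$.

\medskip\noindent
\textbf{A problem in discrete time.}
Let $h=T/J$ and $t_k=kh$, and let $G^k$ be the mean of $G$ on $(t_{k-1},t_k)$. Given $p^1,\dots,p^J\in V'$, we define $v^k\in V$ by $v^0=y^0=0$ and
\begin{equation}\label{euler}
 y^k=\frac{v^k-v^{k-1}}h,\qquad \frac{y^k-y^{k-1}}h+Av^k=G^k+p^k .
\end{equation}
We write $u^k=u_0+v^k$ and $E^k=\frac12(\|y^k\|_H^2+a(v^k,v^k))$. Pairing (\ref{euler}) with $hy^k$ gives
\begin{equation}\label{denergy}
 E^k-E^{k-1}\le h\,(G^k,y^k)+\pair{p^k}{u^k-u^{k-1}} .
\end{equation}
For a probability vector $\pi=(\pi_1,\dots,\pi_J)$, we set
\[
 \alpha_k=\frac1J+M\pi_k,\qquad \theta_1=1,\qquad \theta_{k+1}=\frac{\theta_k}{1+\alpha_k},
\]
so that $e^{-M-1}\le\theta_k\le1$. As unknowns we take $q^k=\theta_kp^k-\theta_{k+1}p^{k+1}$, where $p^{J+1}=0$. We require that
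\begin{equation}\label{lcp}
 q^k\in K^*,\qquad u^k\in K,\qquad \pair{q^k}{u^k}=0,\qquad k=1,\dots,J .
\end{equation}

The map $(q^k)\mapsto(u^k)$ is affine. Its linear part is $(q^k)\mapsto(v^k)$, computed with $G=0$. For this linear part, (\ref{denergy}) and summation by parts give
\[
 \sum_k\pair{q^k}{v^k}=\sum_k\theta_k\pair{p^k}{v^k-v^{k-1}}
 \ge\sum_{k<J}(\theta_k-\theta_{k+1})E^k+\theta_JE^J .
\]
By (\ref{euler}), the right-hand side is at least $c\sum\|q^k\|_{V'}^2$, where $c>0$ depends on $J$ and $M$ but not on $\pi$. Theorem~\ref{LSt} shows that (\ref{lcp}) has a unique solution, which is continuous in $\pi$. We have $p^k\in K^*$, and hence $D^k:=\pair{p^k}{u^k}\ge0$. By Lemma~\ref{fixed}, we can choose $\pi$ such that
\begin{equation}\label{argmax}
 \sum_k\pi_kD^k=\max_kD^k .
\end{equation}

\medskip\noindent
\textbf{Estimates.}
The last condition in (\ref{lcp}) says that $\pair{p^{k+1}}{u^k}=(1+\alpha_k)D^k$ for $k<J$, and that $D^J=0$. We sum (\ref{denergy}) and use $\pair{p^1}{u_0}\ge0$ to obtain
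\begin{equation}\label{key}
 E^k+\sum_{j<k}\alpha_jD^j\le D^k+\sum_{j\le k}h\,(G^j,y^j).
\end{equation}
Let $X=\max_k(\|v^k\|_V+\|y^k\|_H)$. By (\ref{work}), applied to the piecewise linear interpolant of the $v^k$, the last sum is at most $CRX$. Taking $k=J$ and using (\ref{argmax}), we find that $M\max_kD^k\le CRX$. Then (\ref{key}) gives $X^2\le C\max_kE^k\le CRX$. Therefore
\begin{equation}\label{XD}
 X\le CR,\qquad \max_kD^k\le\epsilon_1:=CR^2/M .
\end{equation}

The sequence $\theta_kp^k$ is nonincreasing for $\preceq$, so $t_kp^k\preceq e^{M+1}\sum_{j\le k}hp^j$. By (\ref{euler}), this sum equals $y^k+\sum_{j\le k}h(Av^j-G^j)$. Lemma~\ref{cone}(ii) and (iv) now yield
\begin{equation}\label{pk}
 |\pair{p^k}\psi|\le B\|\psi\|_{t_k},\qquad \|p^k\|_{V'}\le B\,t_k^{-1/2}.
\end{equation}

\medskip\noindent
\textbf{Passage to continuous time.}
Let $v_h$, $u_h$, $p_h$ and $\theta_h$ be the step functions that take the $k$th values on $(t_{k-1},t_k]$. We apply the Arzel\`a--Ascoli theorem to $v_h$. We apply Helly's theorem to $\theta_h$ and to $\pair{\theta_hp_h}\psi$, for $\psi$ in a countable dense subset of $K$, and recall that $V=K-K$. Along a sequence $h\to0$ we then have, for every $t\in(0,T]$,
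\[
 v_h(t)\rightharpoonup v(t)\ \text{in }V,\qquad p_h(t)\rightharpoonup p(t)\ \text{in }V',\qquad\theta_h(t)\to\theta(t).
\]
The function $u=u_0+v$ takes values in $K$. It is Lipschitz in $H$ and weakly continuous in $V$, and $v(0)=0$. The function $\theta p$ takes values in $K^*$ and is nonincreasing. By (\ref{pk}) and dominated convergence,
\begin{equation}\label{limit}
 \dot v(t)+\int_0^t(Av-G)\,ds=\int_0^tp\,ds .
\end{equation}
By (\ref{key}), (\ref{XD}) and weak lower semicontinuity,
\begin{equation}\label{limenergy}
 \|v(t)\|_V+\|\dot v(t)\|_H\le CR,\qquad E_v(t)\le\epsilon_1+\int_0^t(G,\dot v)\,ds .
\end{equation}

We claim that
\begin{equation}\label{limdefect}
 \pair{p(t)}{u(t)}\le\epsilon_1\qquad\text{for almost every }t .
\end{equation}
We divide a compact interval $I\subset(0,T]$ into $L$ equal intervals $I_l$, and denote the mean over $I_l$ by $[\,\cdot\,]_l$. The functions $\theta_h^{-1}$ and $\theta_hp_h$ are monotone and uniformly bounded on $I$. By Lemma~\ref{cone}(ii) and (iii), the oscillations of $p_h$ in the norm of $V'$ satisfy $\sum_l(\operatorname{osc}_{I_l}p_h)^2\le B_I$, with $B_I$ independent of $h$ and $L$. Together with (\ref{XD}), this gives
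\[
 \frac1L\sum_l\pair{[p_h]_l}{[u_h]_l}\le\epsilon_1+B_I'\,L^{-1/2}.
\]
By (\ref{euler}), $[p_h]_l-A[v_h]_l$ is bounded in $H$ as $h\to0$, and so it converges strongly in $V'$. The form $a$ is weakly lower semicontinuous. The last inequality therefore holds for $(u,p)$ as well. Letting $L\to\infty$, we find that the mean of $\pair pu$ over $I$ is at most $\epsilon_1$. This proves (\ref{limdefect}).

\medskip\noindent
\textbf{Smoothing in time.}
We extend $v$, $p$ and $G$ by zero to $t<0$. We fix $0\le\eta\in C_c^\infty((0,1))$ with integral one, and denote convolution with $\tau^{-1}\eta(t/\tau)$ by a subscript $\tau$. Then $u_\tau=u_0+v_\tau$ and $p_\tau$ are smooth on $[0,T]$, with values in $K$ and $K^*$. They satisfy $\ddot v_\tau+Av_\tau=G_\tau+p_\tau$, and $v_\tau$ and $p_\tau$ vanish near $t=0$.

Suppose that, for $0<s\le t$ and all $\psi$,
\begin{equation}\label{star}
 \pair{p(s)}{\psi^\sharp}+\frac1s\int_0^s\pair{p(s')}{\psi^\sharp}\,ds'\le b\,\|\psi\|_s .
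\end{equation}
Then $|\pair{p_\tau(t)}\psi|\le Cb\|\psi\|_t$. To see this, we use the first term if $t\ge2\tau$ and the second if $t<2\tau$. By monotonicity,
\begin{equation}\label{pmono}
 s\,p(s)\preceq\frac{\theta(0+)}{\theta(s)}\int_0^sp(s')\,ds' .
\end{equation}
Thus (\ref{limit}) and (\ref{limenergy}) give (\ref{star}) on $(0,T]$ with $b=B$. Furthermore, (\ref{limdefect}) gives
\begin{equation}\label{pu0}
 0\le\pair{p(s)}{u_0}\le\epsilon_1+b\,\|v(s)\|_s
\end{equation}
almost everywhere, and $\|v(s)\|_s\le CR$. We conclude that $\|p_\tau\|_\cP\le B$ for all $\tau$.

Next, we show that for small $\tau$,
\begin{equation}\label{taudefect}
 \pair{p_\tau(t)}{u_\tau(t)}\le C\epsilon_1,\qquad 0\le t\le T .
\end{equation}
We choose $t_*>0$ so that $G=0$ on $[0,t_*]$ and $\theta(0+)\le2\theta(t_*)$. On this interval $E_v\le\epsilon_1$, and hence $\|v(t)\|_t+\|v_\tau(t)\|_t\le C\epsilon_1^{1/2}$. By (\ref{limit}) and (\ref{pmono}), estimate (\ref{star}) holds there with $b=C\epsilon_1^{1/2}$. With (\ref{pu0}), this proves (\ref{taudefect}) for $t\le t_*$.

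Now let $t\in[t_*/2,T]$. By Lemma~\ref{cone}(iii), $p$ has one-sided limits $p(t\pm)$ in the norm of $V'$; at $t=T$ only the left limit is needed. As $u$ is weakly continuous, (\ref{limdefect}) implies that $\pair{p(t\pm)}{u(t)}\le\epsilon_1$. Hence $\pair{p(s)}{u(s')}\le2\epsilon_1$ for all $s\ne t$ and $s'$ in some neighborhood of $t$. Finitely many such neighborhoods cover $[t_*/2,T]$. This gives (\ref{taudefect}) on $[t_*,T]$ when $\tau$ is small.

Finally, $G$ is smooth and the energy is convex. It follows from (\ref{limenergy}) that for small $\tau$,
\begin{equation}\label{tauwork}
 \int_0^t\pair{p_\tau}{\dot u_\tau}\,ds=E_{v_\tau}(t)-\int_0^t(G_\tau,\dot v_\tau)\,ds\le2\epsilon_1,\qquad0\le t\le T .
\end{equation}
We take $M$ so large that the right-hand sides of (\ref{taudefect}) and (\ref{tauwork}) are at most $\epsilon/2$. We then fix $\tau$ so small that these estimates hold and $\|G_\tau-G\|_\cF<\delta/4$.

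\medskip\noindent
\textbf{Smoothing in space.}
By Lemma~\ref{cone}(i), there are $\varphi_j\in K_c$ with $\|\varphi_j-u_0\|_V\le8^{-j}$. We define a path $\zeta_m$ as follows. It equals $\varphi_m$ for $t\ge2^{-m}$, and $\zeta_m(0)=u_0$. On $[2^{-j-1},2^{-j}]$, $j\ge m$, it runs along the segment from $\varphi_{j+1}$ to $\varphi_j$, with a fixed rescaled smooth profile that is constant near the endpoints. Then $\dot\zeta_m(0)=0$, and $\zeta_m\to u_0$ in $C^2([0,T];V)$.

We choose step functions $u^{(m)}\to u$ in $L^1(0,T;V)$ with values in $K_c$, and extend them by $\varphi_m$ to $t<0$. We also choose step functions $p^{(m)}\to p$ in $L^1(0,T;V')$ whose values are nonnegative elements of $C_c^\infty(\Gamma)$, and extend them by zero. For large $m$ we have $u^{(m)}_\tau=\varphi_m$ on $[0,2^{-m}]$. Hence
\[
 S_m=\big(u_*+u^{(m)}_\tau+\zeta_m-\varphi_m,\ p^{(m)}_\tau\big)
\]
is a relaxed pair. As $m\to\infty$, the difference $S_m-(u_*+u_\tau,p_\tau)$ tends to zero in $C^2([0,T];V\times V')$. By (\ref{WS}), (\ref{G}) and the estimates above, $S_m$ has all the required properties when $m$ is large.
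\end{proof}

\section{Concentration of the pressure}\label{sec:5}

We now add forced surface waves to a relaxed pair. They preserve the local mean of the pressure and move it to places where they also narrow the gap.

\begin{proposition}\label{step}
Under Assumption~\ref{assu}, there is a constant $C_0$ with the following property. Let $S\in\cS$, $d>0$ and $\delta>0$, with $d(S)\le d$. Then there is $\tilde S\in\cS$ such that
\[
 d(\tilde S)\le\tfrac45\,d,\qquad \|\tilde S-S\|\le C_0\sqrt d,\qquad \|\cL\tilde S-\cL S\|_\cF<\delta .
\]
\end{proposition}

\begin{proof}
Let $S=(u,p)$ and $w=\gamma u$. We use a parameter $\lambda\to\infty$. The terms $O(\cdot)$ and $o(1)$ may depend on $S$ and $d$, and they are uniform in $t$. The constants $C$ depend only on the body and the fixed charts.

\medskip\noindent
\textbf{Localization.}
The function $pw$ is continuous and has compact support in $(0,T]\times\Gamma$. For each chart $O$ we choose a smooth function $0\le\chi_O\le1$, with compact support in $\{pw>0\}\cap((0,T]\times O)$. We arrange that the projections of these supports to $\Gamma$ are disjoint and that
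\begin{equation}\label{cut}
 \int_\Gamma\Big(1-\sum_O\chi_O^2\Big)\,pw\le\frac d{10}\qquad\text{for all }t .
\end{equation}
It suffices to omit the set where $pw$ is very small, and a subset of $\Gamma$ of small measure that separates the charts. The perturbations in different charts will have disjoint supports. We describe one of them and drop the index $O$.

Let $f=\chi p$. On $\operatorname{supp}\chi$, the functions $p$ and $w$ are bounded above and below by positive constants. We can thus choose a smooth positive function $b$ on $[0,T]\times\overline O$ with
\begin{equation}\label{b}
 \frac w{4\kappa p}\le b\le\frac w{3\kappa p}\qquad\text{on }\operatorname{supp}\chi .
\end{equation}

\medskip\noindent
\textbf{Construction of the profile.}
Let $N=\lceil e^{\lambda^2}\rceil$ and
\[
 m_k(t,x')=\Big(1-\frac kN\Big)_+(1+k)^{-1/(\lambda b(t,x'))},\qquad k\ge0 .
\]
This sequence is convex in $k$, being a product of two nonnegative, nonincreasing, convex sequences. Also $m_0=1$. By Lemma~\ref{fejer},
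\begin{equation}\label{pos}
 1+2\sum_{k\ge1}m_k\cos k\vartheta\ge0,\qquad\vartheta\in\R .
\end{equation}
Comparison with an integral shows that, uniformly,
\begin{equation}\label{sums}
 \sum_{k\ge1}\frac{m_k}{k\lambda}=b+o(1),\qquad \sum_{k\ge1}\frac{m_k^2}{k\lambda}=\frac b2+o(1).
\end{equation}
Each derivative of $m_k$ in $(t,x')$ produces at most one factor $\lambda^{-1}\log(1+k)$. Hence $\|m_k\|_{C^4}=O((1+k)^{-c/\lambda})$, where $c=1/(2\max b)$. We set
\[
 \varrho_k=\frac{(1+|k|)^{-c/\lambda}}{|k|\lambda},\qquad\text{so that}\qquad\sum_{k\ne0}\varrho_k=O(1).
\]
Suppose that functions $g_{kl}$, indexed by nonzero integers, are supported in a fixed compact subset of $O$ and satisfy $\|g_{kl}\|_{C^2}=O(\varrho_k+\varrho_l)$. Two integrations by parts in $x_1$ give
\begin{equation}\label{orth}
 \sum_{k\ne l}\Big|\int g_{kl}\,e^{\ii(k-l)\lambda\phi}\,dx'\Big|=O(\lambda^{-2}).
\end{equation}

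We define
\[
 u'=2\operatorname{Re}\sum_{k=1}^N\mathcal U_{k\lambda}(fm_k),\qquad p'=2f\sum_{k=1}^Nm_k\cos k\lambda\phi .
\]
The pair $\tilde S$ is obtained by adding to $S$ the pairs $(u',p')$ from all charts. By Lemma~\ref{wkb}, the load changes by $\sum_kO((k\lambda)^{-2})=O(\lambda^{-2})$ in $\cF$.

\medskip\noindent
\textbf{The sign conditions.}
The functions $u'$ and $p'$ are smooth and vanish near $t=0$. By (\ref{pos}), $p+p'\ge p-f\ge0$. The trace $\gamma u'$ is supported in $\operatorname{supp}\chi$, and by (\ref{sign}),
\begin{equation}\label{trace}
 \gamma u'=-2\kappa f\sum_{k=1}^N\frac{m_k}{k\lambda}\cos k\lambda\phi+O(\lambda^{-2}).
\end{equation}
By (\ref{b}) and (\ref{sums}), $\gamma u'\ge-\frac23w-o(1)$. Since $w$ has a positive lower bound on $\operatorname{supp}\chi$, we have $w+\gamma u'\ge0$ for large $\lambda$. Thus $\tilde S\in\cS$.

\medskip\noindent
\textbf{The size of the perturbation.}
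Up to an error $O((k\lambda)^{-3/2})$ in $L^2(\Omega)$, the function $\mathcal U_{k\lambda}(fm_k)$ vanishes, and its gradient in space and time equals
\[
 \chi_0(z)\,fm_k\,e^{\ii k\lambda\phi}\,\Theta_1(x',k\lambda z).
\]
Here $\Theta_1$ is a fixed, exponentially decaying profile. The errors add up to $o(1)$. We square the sum of the main terms and integrate first in $z$. The off-diagonal terms are covered by (\ref{orth}). Using (\ref{sums}) and (\ref{b}) for the diagonal terms, we obtain
\[
 \|u'(t)\|_V^2+\|\dot u'(t)\|_H^2\le C\int_\Gamma f^2b+o(1)\le Cd+o(1).
\]

By the trace theorem, $\|p'(t)\|_{V'}\le C\|\langle D\rangle^{-1/2}p'(t)\|_{L^2(\R^{n-1})}$ in the chart. Plancherel's theorem gives
\[
 \langle D\rangle^{-1/2}\big(fm_ke^{\ii k\lambda\phi}\big)=(k\lambda)^{-1/2}fm_ke^{\ii k\lambda\phi}+O((k\lambda)^{-3/2})\quad\text{in }L^2 .
\]
Applying (\ref{orth}) again, we find that $\|p'(t)\|_{V'}^2\le Cd+o(1)$.

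For smooth $\psi$, integration by parts gives $\pair{p'(t)}\psi=O(\lambda^{-2})$. As $p'(t)$ is bounded in $V'$, it tends to zero uniformly on compact subsets of $V$. In particular,
\begin{equation}\label{weak}
 \pair{p'(t)}{u_0}=o(1),\qquad \pair{p'(t)}{u(t)}=o(1).
\end{equation}
It follows that $\|\tilde S-S\|\le C_0\sqrt d$ for large $\lambda$.

\medskip\noindent
\textbf{The defect.}
By (\ref{trace}) and integration by parts, $\pair{p(t)}{u'(t)}=o(1)$. Since $p'\ge-f$ and $\int_\Gamma p'=o(1)$, the function $p'(t)$ is bounded in $L^1(\Gamma)$. The error in (\ref{trace}) therefore contributes $o(1)$ to $\pair{p'}{u'}$. By (\ref{orth}), (\ref{sums}) and (\ref{b}),
\[
 \pair{p'(t)}{u'(t)}=-2\int_\Gamma\kappa f^2\sum_{k\ge1}\frac{m_k^2}{k\lambda}+o(1)
 \le-\frac14\int_\Gamma\chi^2pw+o(1).
\]
We sum over the charts and use (\ref{cut}) and (\ref{weak}). This gives
\[
 d(\tilde S)\le\tfrac34\,d+\tfrac1{40}\,d+o(1),
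\]
which is less than $\frac45d$ for large $\lambda$.
\end{proof}

\section{Existence of solutions}\label{sec:6}

We alternate the two constructions. Proposition~\ref{step} reduces the defect, and a convex combination with a pair from Proposition~\ref{relaxed} reduces the error in the load.

\begin{theorem}\label{main}
Let the body be as in Section~\ref{sec:2}. Suppose that it is isotropic or, more generally, that Assumption~\ref{assu} holds. Let $T>0$, $u_0\in K_g$, $u_1\in H$ and $F\in\cF$. Then the dynamic Signorini problem has a solution in the sense of Definition~\ref{def}. For any $\epsilon>0$, the solution can be chosen so that $t^{1/2}\|p(t)\|_{V'}$ is bounded and
\begin{equation}\label{energy}
 E_u(t)\le E_u(0)+\int_0^t\pair F{\dot u}\,ds+\epsilon,\qquad 0\le t\le T .
\end{equation}
\end{theorem}

\begin{proof}
As before, we take $g=0$. Let $R=\|F\|_\cF+1$, and let $0<d_0\le1$. We take $B_0=B_0(R)$ and $B=B(R,d_0)\ge1$ from Proposition~\ref{relaxed}, and set
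\[
 d_j=\Big(\frac9{10}\Big)^jd_0,\qquad B_*=B+C_0\sum_{j\ge0}\sqrt{d_j},\qquad r_j=\frac{d_j}{20B_*(1+3B_*)} .
\]
We construct pairs $S_j=(u^{(j)},p^{(j)})\in\cS$ such that
\begin{equation}\label{induction}
 d(S_j)\le d_j,\qquad\|\cL S_j-F\|_\cF<r_j,\qquad\|S_j\|\le B+C_0\sum_{i<j}\sqrt{d_i}.
\end{equation}
Proposition~\ref{relaxed} provides $S_0$, which also satisfies $\|u^{(0)}\|_\cE\le B_0$ and $W_{S_0}\le d_0$.

Suppose that $S_j$ is given. Proposition~\ref{step} yields $\tilde S\in\cS$ with
\[
 d(\tilde S)\le\tfrac45d_j,\qquad\|\tilde S-S_j\|\le C_0\sqrt{d_j},\qquad\|\cL\tilde S-F\|_\cF<r_j .
\]
The load
\[
 \hat F=F-\frac{1-r_j}{r_j}\,(\cL\tilde S-F)
\]
has norm at most $R$. By Proposition~\ref{relaxed}, there is $\hat S\in\cS$ with $\|\hat S\|\le B$ and $\|\cL\hat S-\hat F\|_\cF<\frac9{10}$. We define
\[
 S_{j+1}=(1-r_j)\tilde S+r_j\hat S\in\cS .
\]
Then $\cL S_{j+1}-F=r_j(\cL\hat S-\hat F)$, which has norm less than $r_{j+1}$. The bound on $\|S_{j+1}\|$ follows from convexity. To estimate the defect, we expand the pairing. The terms that involve $\hat S$ have total weight at most $2r_j$, so (\ref{bilinear}) gives
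\[
 d(S_{j+1})\le\tfrac45d_j+2r_jB_*(1+3B_*)=d_{j+1}.
\]
This proves (\ref{induction}) for all $j$. Moreover,
\begin{equation}\label{cauchy}
 \|S_{j+1}-S_j\|\le C_0\sqrt{d_j}+2B_*r_j\le(C_0+1)\sqrt{d_j}.
\end{equation}

Thus $u^{(j)}$ converges in $\cE$ to some $u$, which has the prescribed initial data. By Lemma~\ref{cone}(iv), $t^{1/2}p^{(j)}(t)$ converges in $V'$ uniformly on $(0,T]$. We denote the limit by $t^{1/2}p(t)$. Then $p$ is continuous on $(0,T]$, and $p^{(j)}\to p$ in $L^1(0,T;V')$. Since $\cL S_j\to F$, we have $\ddot u+Au=F+p$. The cones $K$ and $K^*$ are closed, and for every $t>0$,
\[
 \pair{p(t)}{u(t)}=\lim_{j\to\infty}\pair{p^{(j)}(t)}{u^{(j)}(t)}=0 .
\]
Hence (\ref{compl}) holds, and $u$ is a solution.

By (\ref{cauchy}), $\|u-u^{(0)}\|_\cE\le C\sqrt{d_0}$. Also $\|\cL S_0-F\|_\cF\le d_0$. With (\ref{work}), we find that
\[
 W(u,F)(t)\le W_{S_0}(t)+C(B_0+R)\sqrt{d_0}\le d_0+C(B_0+R)\sqrt{d_0}.
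\]
Neither $C$ nor $B_0$ depends on $d_0$. We obtain (\ref{energy}) by choosing $d_0$ small.
\end{proof}

\begin{remark}
The final state of a solution is again admissible. We can therefore apply the theorem successively on the intervals $[j-1,j]$, with errors $2^{-j}\epsilon$. This gives a motion for all $t\ge0$ that is continuous in the energy norm and satisfies (\ref{energy}). Its pressure is locally integrable in $V'$, and (\ref{VI}) holds at all non-integer times.
\end{remark}

\begin{remark}
As in the static theory, the pressure $p(t)$ is a nonnegative measure of finite energy, and complementarity holds in the duality between $V'$ and $V$. We do not claim that this measure has a density. We also do not know whether one can take $\epsilon=0$ in (\ref{energy}) for all data. A weak limit of our solutions as $\epsilon\to0$ satisfies the exact energy inequality, but our estimates do not show that its defect vanishes.
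\end{remark}

\appendix
\section{Auxiliary results}\label{app}

We collect the standard facts used in the main text. The first is the linear energy identity: if $u\in\cE$ and $\ddot u+Au=G\in\cF$, then $W(u,G)=0$. It follows by mollification in time. The second is the theorem of Lions and Stampacchia \cite{LSt}, stated for a cone.

\begin{theorem}\label{LSt}
Let $\mathcal C$ be a closed convex cone in a real Hilbert space $Y$, and let $\ell\in Y'$. Let $\mathcal A:Y\to Y'$ be bounded and linear, with $\pair{\mathcal Aq}q\ge c\|q\|^2$ for some $c>0$. There is a unique $q\in\mathcal C$ such that $\mathcal Aq+\ell$ is nonnegative on $\mathcal C$ and vanishes at $q$. It depends continuously on $(\mathcal A,\ell)$.
\end{theorem}

\begin{lemma}\label{fixed}
Let $D^1,\dots,D^J$ be continuous real functions on the simplex of probability vectors in $\R^J$. There is $\pi$ with $\sum_k\pi_kD^k(\pi)=\max_kD^k(\pi)$.
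\end{lemma}

\begin{proof}
We assign to $\pi$ the set of probability vectors carried by the indices at which $D^k(\pi)$ is maximal. This correspondence has a closed graph and nonempty convex values. It has a fixed point by Kakutani's theorem \cite{Kakutani}.
\end{proof}

\begin{lemma}\label{fejer}
If $(m_k)_{k\ge0}$ is convex and vanishes for large $k$, then $m_0+2\sum_{k\ge1}m_k\cos k\vartheta\ge0$.
\end{lemma}

\begin{proof}
We have $m_k=\sum_{j\ge1}j\,(m_{j-1}-2m_j+m_{j+1})(1-k/j)_+$. The sum in question is therefore a combination of Fej\'er kernels with nonnegative coefficients.
\end{proof}

\end{document}
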